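\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\mbf}{\boldsymbol}
\newcommand{\e}{\varepsilon}

\begin{document}
\title[Local Laws for Consecutive Coefficients]{The Local Distribution of Consecutive Fourier Coefficients of Hecke Cusp Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove local forms of the multivariate Erd\H{o}s--Kac theorem, sharp up to a factor $(\log\log x)^{o(1)}$, for any number of shifts. If $\lambda_1,\ldots,\lambda_k$ are the normalized coefficients of primitive non-CM cusp forms and $(a_1,\ldots,a_k)$ is admissible, then the vector $(\lambda_j(n+a_j))_j$ agrees with any prescribed vector of typical size, in sign and to any fixed relative accuracy, for
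$$
x(\log\log x)^{-k/2+o(1)}
$$
integers $n\leq x$. The method also applies to the divisor function, and shows that the number of $n\leq x$ with $d(n+1)=\cdots=d(n+k)$ is
$$
x(\log\log x)^{-(k-1)/2+o(1)}.
$$
The results are unconditional and hold for every large $x$. They contain, in quantitative form, the conjecture on monotone chains of Ramanujan's function stated by Klurman and Mangerel. The main tool is an inequality showing that correlations of arbitrary dilation-invariant functions cannot concentrate on an event defined by the medium-sized prime factors of other shifts.
\end{abstract}

\maketitle

\section{Introduction}

Let $g:\mb{N}\to\mb{R}$ be multiplicative and let $a_1,\ldots,a_k$ be distinct non-negative integers. Apart from the influence of small primes, one expects $g(n+a_1),\ldots,g(n+a_k)$ to behave independently. When $\log|g|$ obeys an Erd\H{o}s--Kac law, sieve methods confirm this at the scale $\sqrt{\log\log n}$ of the standard deviation, where the large prime factors are invisible. It is much harder to prescribe the signs of these values, or their sizes to within a factor close to $1$, since a single large prime factor can change both. This paper concerns that local problem.

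Throughout, a \emph{primitive form} is a holomorphic cuspidal newform $f=\sum_n\lambda_f(n)n^{(m-1)/2}e(nz)$ of some weight $m\geq2$ and arbitrary level, with trivial nebentypus and $\lambda_f(1)=1$. We write $\log_j$ for the $j$-fold iterated logarithm. For non-CM $f$, work of Luca, Radziwi\l\l\ and Shparlinski \cite{LRS} and of Thorner \cite{Tho} shows that $\log|\lambda_f(n)|$, taken over those $n\leq x$ with $\lambda_f(n)\neq0$, is asymptotically normal with mean $-\frac12\log_2x$ and variance $c\log_2x$, where $c=\frac12+\frac{\pi^2}{12}$. Klurman and Mangerel \cite{KM} extended this to $k$ shifts. They were motivated by the following problem on Ramanujan's function.

\begin{conj}[{\cite[Conjecture 1.2]{KM}}]\label{conj:KM}
If $\tau(a_1)\cdots\tau(a_k)\neq0$, then for infinitely many $n$ the numbers $\tau(n+a_j)$ are non-zero and satisfy $\tau(n+a_1)<\cdots<\tau(n+a_k)$.
\end{conj}

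The analogue for $|\tau|$ is due to Bilu, Deshouillers, Gun and Luca \cite{BDGL}, and with positive density to \cite{KM}. For $\tau$ itself, \cite{KM} obtains positive upper density when $k\leq3$, using the correlation estimates of \cite{Tao,TT1}, and treats larger $k$ under Elliott's conjecture.

Our estimates are sharp up to a bounded power of
$$
\mc{L}=\mc{L}(x):=\exp\left(\sqrt{\log_3x\,\log_4x}\right)=(\log_2x)^{o(1)}.
$$
We always assume that $k\geq2$, and that $x$ is large in terms of the fixed data.

\subsubsection{\bf Signed values of cusp forms.}
We begin with a special case, which counts the $n$ for which $k$ values of $\tau$ stand in prescribed proportions.

\begin{cor}\label{cor:tau}
Suppose that $\tau(a_1)\cdots\tau(a_k)\neq0$, and let $I_2,\ldots,I_k\subset\mb{R}\setminus\{0\}$ be compact intervals of positive length. Then
$$
\left|\left\{n\leq x:\ \tau(n+a_1)\neq0,\ \frac{\tau(n+a_j)}{\tau(n+a_1)}\in I_j\ \ (2\leq j\leq k)\right\}\right|=\frac{x\,\mc{L}^{O(1)}}{(\log_2x)^{(k-1)/2}}.
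$$
Moreover, for each choice of signs, at least $x\mc{L}^{-O(1)}$ integers $n\leq x$ are such that the $\tau(n+a_j)$ have these signs and $|\tau(n+a_1)|<\cdots<|\tau(n+a_k)|$. In particular, Conjecture \ref{conj:KM} holds.
\end{cor}

The general result needs only a hypothesis that is plainly necessary.

\begin{defn}
The tuple $\mbf{a}=(a_1,\ldots,a_k)$ is \emph{admissible} for $g_1,\ldots,g_k$ if there is an integer $n_0$ with $n_0+a_j\geq1$ and $g_j(n_0+a_j)\neq0$ for all $j$.
\end{defn}

\begin{thm}\label{thm:cusp}
Let $\lambda_1,\ldots,\lambda_k$ be the normalized coefficients of primitive non-CM forms, not necessarily distinct, and let $\mbf{a}$ be admissible for them. Fix $0<\e<1$ and $B\geq1$. Let $y_1,\ldots,y_k$ be real numbers, of any signs, with
$$
\log|y_j|=-\tfrac12\log_2x+\xi_j\sqrt{c\log_2x},\qquad|\xi_j|\leq B\sqrt{\log_3x}.
$$
Let $\mc{N}(x;\mbf{y})$ be the number of $n\leq x$ such that $|\lambda_j(n+a_j)/y_j-1|\leq\e$ for all $j$. Then
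$$
\frac{x\,e^{-\frac12(\xi_1^2+\cdots+\xi_k^2)}}{(\log_2x)^{k/2}}\,\mc{L}^{-C}\leq\mc{N}(x;\mbf{y})\leq\frac{x}{(\log_2x)^{k/2}}\,\mc{L}^{C},
$$
where $C$ depends only on the forms, $\mbf{a}$, $\e$ and $B$. In particular, $\mc{N}(x;\mbf{y})=x(\log_2x)^{-k/2+o(1)}$ uniformly for bounded $\xi_1,\ldots,\xi_k$.
\end{thm}

\subsubsection{\bf Runs of equal values of the divisor function.}
The local problem has a longer history for the divisor function $d(n)$ and the number $\omega(n)$ of distinct prime factors. Erd\H{o}s and Mirsky \cite{EM} asked about consecutive integers, and longer runs, on which $d$ is constant. Heath-Brown \cite{HB} showed that $d(n)=d(n+1)$ has $\gg x(\log x)^{-7}$ solutions $n\leq x$, and Hildebrand \cite{Hil} improved this to $x(\log_2x)^{-3}$. Erd\H{o}s, Pomerance and S\'ark\"ozy \cite{EPS} proved the upper bound $O(x(\log_2x)^{-1/2})$.

Tao and Ter\"av\"ainen \cite{TT2} recently closed this gap, with an asymptotic formula for almost all $x$, and Andreevski \cite{And} built on their work to prove a local limit theorem for $(\omega(n),\omega(n+1))$. These results rest on quantitative two-point correlation estimates originating with Pilatte \cite{Pil} (see also \cite{OAI}). For $k\geq3$ there are good upper bounds \cite{Gou}, but we know of no earlier lower bound with the correct exponent.

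\begin{cor}\label{cor:runs}
For every $k\geq2$,
$$
|\{n\leq x:\ d(n+1)=d(n+2)=\cdots=d(n+k)\}|=\frac{x\,\mc{L}^{O(1)}}{(\log_2x)^{(k-1)/2}}.
$$
The same holds with $\omega$ in place of $d$.
\end{cor}

This too comes from a pointwise statement.

\begin{thm}\label{thm:div}
Fix distinct non-negative integers $a_1,\ldots,a_k$ and $B\geq1$. Uniformly for integers $t_j=\log_2x+\xi_j\sqrt{\log_2x}$ with $|\xi_j|\leq B\sqrt{\log_3x}$, we have
$$
|\{n\leq x:\ \omega(n+a_j)=t_j\text{ for all }j\}|=\frac{x\,e^{-\frac12(\xi_1^2+\cdots+\xi_k^2)}}{(\log_2x)^{k/2}}\,\mc{L}^{O(1)}.
$$
There is a positive integer $m_0=m_0(\mbf{a})$ such that the same estimate holds for the number of $n\leq x$ with $d(n+a_j)=m_02^{t_j}$ for all $j$.
\end{thm}

\begin{rem}
We do not obtain asymptotic formulae, nor the density $1/k!$ predicted for monotone chains in \cite{KM}. The expected asymptotic in Theorem \ref{thm:div} would imply the $k$-point case of Elliott's conjecture for $(-1)^{\omega(n)}$. Our proof also relies on the fact that $\lambda_f$, $d$ and $2^\omega$ are not completely multiplicative, so it does not apply to $\Omega(n)$ or to the Liouville function.
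\end{rem}

\subsection{Main technical propositions.}\label{sec:props}
We treat two cases together.
\begin{itemize}
\item[(H)] $g_j=\lambda_j$ as in Theorem \ref{thm:cusp}. Put $\Gamma=\mb{R}^\times$, $\alpha=-\frac12$, $\sigma=\sqrt c$, and fix $0<\e<1$.
\item[(D)] $g_1=\cdots=g_k=g$, where $g=d$ or $g=2^\omega$. Put $\Gamma=2^{\mb{Z}}$, $\alpha=\sigma=\log2$ and $\e=0$.
\end{itemize}
In both cases $|g_j|\leq d$ (by Deligne's bound in case (H)), and $\mbf{a}$ is admissible. We set $h_j=\log|g_j|$. For non-zero real numbers, $A\approx_\e A'$ means that $e^{-\e}\leq A/A'\leq e^\e$. In case (D) this relation is equality.

For $N\geq2$, call the elements of $\mc{E}=\{1,\ldots,N\}^k$ \emph{edges}. The $j$th \emph{vertex} of an edge $e$ is the pair $v_j(e)=(j,(e_i)_{i\neq j})$, and it is said to have \emph{type} $j$. The set $\mc{V}$ of vertices has $r=kN^{k-1}$ elements, and each vertex lies on $N$ edges.

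\begin{prop}\label{prop:config}
Let $N$ be sufficiently large, and let $p_0\geq2$. There are distinct positive integers $b_v$ $(v\in\mc{V})$, positive integers $c_v,q_e,s_e,Q,M_0,m_0$, and numbers $\Theta,\kappa_{e,j}\in\Gamma$, with $m_0=1$ unless $g_j=d$, having the following properties. Here $M$ is any positive integer with $M\equiv M_0\pmod Q$.
\begin{enumerate}[label=(\alph*)]
\item $Q$ is divisible by every $c_v$, by every prime $p\leq p_0$, and by $2(b_v-b_{v'})$ for $v\neq v'$. Each $(M+b_v)/c_v$ is an integer coprime to $Q$, and $g_j(c_v)\in m_0\Gamma$ if $v$ has type $j$.
\item For each edge $e$, the number $n_e(M)=(M+s_e)/q_e$ is an integer, and
$$
g_j(n_e(M)+a_j)=\kappa_{e,j}\,g_j(M+b_{v_j(e)})\qquad(1\leq j\leq k).
$$
\item Suppose that $\mc{T}\subseteq\mc{V}$ contains all the vertices of at least half of the edges. Let $\zeta_v\in\Gamma$ satisfy $\big|\log|\zeta_v/\Theta|\big|\leq2(\log r)^3$ for $v\in\mc{T}$. Then some edge $e$ with vertices in $\mc{T}$ satisfies $\kappa_{e,j}\zeta_{v_j(e)}\approx_{2\e}1$ for all $j$.
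\end{enumerate}
\end{prop}

The second proposition is responsible for the sharp exponents. Here and for the rest of the paper we put
\begin{gather*}
\Lambda=\log_2x,\qquad L=\log_3x,\qquad u=\lfloor\mc{L}\rfloor,\qquad X=x/10,\\
H=(8u)^{2u},\qquad w=H^5,\qquad z=x^{1/H^4}.
\end{gather*}
If $P$ is a set of primes, the \emph{$P$-part} of $n$ is its largest divisor composed of primes from $P$.

\begin{prop}\label{prop:removal}
Fix a finite set $\mc{V}$, a non-empty subset $\mc{I}$, distinct positive integers $b_v$ $(v\in\mc{V})$, and integers $M_0$ and $Q>\max|b_v-b_{v'}|$. Let $P$ be a set of primes in $(4u,8u]$, and let $1\leq J\leq u$ be an integer. Let $\mc{M}$ be the set of positive $M\equiv M_0\pmod Q$ for which the $P$-part of $M+b_v$ is a product of $J$ distinct primes when $v\in\mc{I}$, and equals $1$ when $v\notin\mc{I}$.

For $v\in\mc{I}$, let $F_v:\mb{N}\to\{0,1\}$ be any function with $F_v(pn)=F_v(n)$ for all $n$ and all $p\in P$. For $v\notin\mc{I}$, let $G_v(n)\in\{0,1\}$ depend only on the set of prime factors of $n$ in $(w,z]$, and let $\rho_v$ be its expectation when each $p\in(w,z]$ belongs to this set independently with probability $1/p$. Put
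$$
F(M)=\prod_{v\in\mc{I}}F_v(M+b_v),\qquad G(M)=\prod_{v\notin\mc{I}}G_v(M+b_v),\qquad\rho=\prod_{v\notin\mc{I}}\rho_v.
$$
Then
$$
\sum_{\substack{X<M\leq2X\\M\in\mc{M}}}F(M)G(M)\leq2\rho\sum_{\substack{M\leq5X\\M\in\mc{M}}}F(M)+O_{\mc{V}}\left(xu^{1-J}\right).
$$
\end{prop}

\subsection{Organization of the paper and proof strategy}
We cannot control the large prime factors of $n+a_1,\ldots,n+a_k$. We therefore consider $N^k$ tuples $(n_e+a_j)_j$ at once, chosen so that their large prime factors all come from only $r=kN^{k-1}$ integers $M+b_v$. Because $g_j$ is not completely multiplicative, congruences modulo prime powers let us choose the factors $\kappa_{e,j}$ essentially at will. If they are chosen at random, then whatever contributions of controlled size the large primes make, some edge cancels them. This gives Proposition \ref{prop:config}, which is proved in Section \ref{sec:config} after some preliminaries in Section \ref{sec:prelim}.

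In Section \ref{sec:sieve} we find many $M$ for which most of the $g_j(M+b_v)$ are within a bounded factor of their targets. Each of the $r$ vertices costs a factor of about $\Lambda^{-1/2}$. By itself this would give the exponent $r/2$, where we want $k/2$.

Proposition \ref{prop:removal}, proved in Section \ref{sec:removal}, recovers the cost of the $r-k$ vertices off the successful edge. We dilate by integers with $u$ prime factors from $P$ and look inside a short interval. There the vertices in $\mc{I}$ are shared by very many dilates, while the other vertices are not shared at all. So $G$ selects a random sample of the dilates, whereas $F$ is described by comparatively few bits, and a union bound over all possible $F$ is affordable. The theorems are deduced in Section \ref{sec:deduc}.

Several of these ideas have precedents. Sharing large factors among many pairs of consecutive integers is Heath-Brown's device \cite{HB}, and it was combined with integers having a normal number of prime factors in \cite{Hil}. Sieved linear forms with prescribed small factors are used for Hecke eigenvalues in \cite{BDGL}. Our indexing of edges and vertices is familiar from the hypergraph approach to Szemer\'edi's theorem \cite{FR}. Dilation by small primes inside a short interval, followed by a concentration inequality, comes from \cite{Tao}, and dilation by products of primes from \cite{Pil}. The union bound resembles the argument that random sampling preserves the cuts of a graph \cite{BK}. We use no result on correlations of multiplicative functions.

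\section{Hecke Eigenvalues at Primes and a Probabilistic Model}\label{sec:prelim}

We have $u=\Lambda^{o(1)}$ and $e^u\leq H\leq(\log x)^{o(1)}$, and $u$ exceeds every fixed power of $L$. Thus $e^{-\eta u}$ is smaller than any fixed power of $1/\Lambda$ when $\eta>0$ is fixed. By Mertens' theorem,
\begin{equation}\label{eq:outside}
\sum_{p\leq w}\frac1p+\sum_{z<p\leq2x}\frac1p\ll u\log u.
\end{equation}
Let $d\mu(t)=\frac1{2\pi}\sqrt{4-t^2}\,dt$ be the Sato--Tate measure on $[-2,2]$.

\begin{lem}\label{lem:ST}
Let $\lambda=\lambda_f$, where $f$ is a primitive non-CM form.
\begin{enumerate}[label=(\alph*)]
\item Uniformly for intervals $I\subseteq[-2,2]$ and $3\leq Y\leq Y'$,
\begin{align*}
|\{p\leq Y:\lambda(p)\in I\}|&=\left(\mu(I)+O_f((\log Y)^{-1/3})\right)\pi(Y),\\
\sum_{\substack{Y<p\leq Y'\\\lambda(p)\in I}}\frac1p&=\mu(I)\log\frac{\log Y'}{\log Y}+O_f((\log Y)^{-1/3}).
\end{align*}
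\item There is a set $\mc{B}_f$ of primes with $\sum_{p\in\mc{B}_f}1/p<\infty$ such that, for $p\notin\mc{B}_f$, no $\lambda(p^\nu)$ vanishes and the ratios $\lambda(p^\nu)/\lambda(p^{\nu+1})$, $\nu\geq0$, are dense in $\mb{R}$.
\item Let $\Psi$ be a polynomial of degree at most $r$, where $r\geq3$, and put
$$
E(Y;q)=\max_{(a,q)=1}\Big|\sum_{\substack{p\leq Y\\p\equiv a\ (\mathrm{mod}\ q)}}\Psi(\lambda(p))-\frac{\pi(Y)}{\varphi(q)}\int\Psi\,d\mu\Big|.
$$
Then $\sum_{q\leq Y^{1/r}}E(Y;q)\ll_{f,r,\Psi,A}Y(\log Y)^{-A}$ for every $A>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from \cite[Theorem 1.1]{Tho} and partial summation.

For (b), write $\lambda(p)=2\cos\theta_p$. Let $\mc{B}_f$ consist of the primes dividing the level and those with $\theta_p/\pi\in\mb{Q}$. For the latter, $e^{2i\theta_p}$ is a root of unity of degree at most $2$ over the coefficient field of $f$. There are thus finitely many possibilities for $\lambda(p)$, and (a) gives the convergence. For $p\notin\mc{B}_f$ we have $\lambda(p^\nu)=\sin((\nu+1)\theta_p)/\sin\theta_p\neq0$, and the numbers
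$$
\lambda(p^{\nu+1})/\lambda(p^\nu)=\cos\theta_p+\sin\theta_p\cot((\nu+1)\theta_p)
$$
are dense in $\mb{R}$. So are their reciprocals.

For (c) we use \cite[Theorem 1.1]{JLTW}. It states that if $\Pi$ is a self-dual cuspidal representation of $\mathrm{GL}_n/\mb{Q}$ with no non-trivial quadratic self-twist, then
$$
\sum_{q\leq Y^{1/\max(2,n/2)}(\log Y)^{-A'}}\ \max_{(a,q)=1}\Big|\sum_{\substack{p\leq Y\\p\equiv a\ (\mathrm{mod}\ q)}}\lambda_\Pi(p)\Big|\ll_{\Pi,A}\frac Y{(\log Y)^A}
$$
for a suitable $A'=A'(A,n)$. For $i\geq1$, the self-dual representation $\mathrm{Sym}^if$ of $\mathrm{GL}_{i+1}$ is cuspidal by Newton and Thorne \cite{NT}. At unramified primes its coefficient is $U_i(\lambda(p)/2)$, with $U_i$ the Chebyshev polynomial of the second kind. A quadratic self-twist would make this vanish for half of the primes, contrary to (a). Now expand $\Psi(t)$ in the $U_i(t/2)$, $0\leq i\leq r$, and treat the constant term $\int\Psi\,d\mu$ by the Bombieri--Vinogradov theorem.
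\end{proof}

\begin{lem}\label{lem:model}
There is a constant $C_0\geq1$, depending only on $g_1,\ldots,g_k$, with the following property. Let $\mc{P}$ be a set of primes $p\leq x$ with $|g_j(p)|\geq1/\Lambda$, such that $\sum_{p\leq x,\,p\notin\mc{P}}1/p\leq\Lambda^{1/3}$. Let $S=\sum_{p\in\mc{P}}h_j(p)I_p$, where the $I_p\in\{0,1\}$ are independent with mean $1/p$.
\begin{enumerate}[label=(\alph*)]
\item For $Y\in\mb{R}$ and $R\geq1$ we have $\mb{P}(|S-Y|\leq R)\ll R\Lambda^{-1/2}$.
\item If $Y=\alpha\Lambda+\sigma\xi\sqrt\Lambda+O(\Lambda^{1/3})$ with $|\xi|\leq B\sqrt L$, and $C_0\leq R\leq\Lambda^{1/3}$, then
$\mb{P}(|S-Y|\leq R)\asymp R\Lambda^{-1/2}e^{-\xi^2/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
On $\mc{P}$ we have $|h_j(p)|\leq L$, and
\begin{gather*}
\sum_{p\in\mc{P}}\frac{h_j(p)}p=\alpha\Lambda+O(\Lambda^{1/3}L),\qquad\sum_{p\in\mc{P}}\frac{h_j(p)^2}p=\sigma^2\Lambda+O(\Lambda^{1/3}L^2),\\
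\sum_{p\in\mc{P}}\frac{|h_j(p)|^3}p\ll\Lambda.
\end{gather*}
In case (D) this is Mertens' theorem. In case (H) it follows from Lemma \ref{lem:ST}(a), because $(\log|t|)^i1_{|t|\geq1/\Lambda}$ has total variation $O(L^i)$ on $[-2,2]$, while $\int\log|t|\,d\mu=-\frac12$ and $\int(\log|t|)^2d\mu=c$. The Berry--Esseen theorem now has error $O(\Lambda^{-1/2})$, and (a) follows.

For (b), put $\beta=\xi/(\sigma\sqrt\Lambda)$, so that $\beta h_j(p)=o(1)$ uniformly. Taylor expansion gives $\log\mb{E}e^{\beta S}=\beta\alpha\Lambda+\xi^2/2+o(1)$. Let $\mb{P}_\beta$ be the probability measure with density proportional to $e^{\beta S}$. When $|S-Y|\leq R$ we have $\beta S=\beta\alpha\Lambda+\xi^2+o(1)$, and so
$$
\mb{P}(|S-Y|\leq R)=e^{-\xi^2/2+o(1)}\,\mb{P}_\beta(|S-Y|\leq R).
$$
Under $\mb{P}_\beta$ the $I_p$ are independent with means $(1+o(1))/p$. By Taylor expansion again, $S$ has mean $Y+o(\sqrt\Lambda)$ and variance $(\sigma^2+o(1))\Lambda$. The Berry--Esseen theorem gives
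$$
\mb{P}_\beta(|S-Y|\leq R)=\frac{(2+o(1))R}{\sigma\sqrt{2\pi\Lambda}}+O_{g_j}(\Lambda^{-1/2}),
$$
which suffices if $C_0$ is large.
\end{proof}

Next we need a version of the Kubilius model \cite{Kub} with a growing number of shifts.

\begin{lem}\label{lem:indep}
Let $\mc{H}$ be a set of integers in $[0,H^2)$. Let $n$ be uniformly distributed on an arithmetic progression with at least $x^{1/2}$ terms, whose common difference has no prime factor exceeding $w$. Then the array $(1_{p|n+b})_{b\in\mc{H},\,w<p\leq z}$ is within $O(1/H)$, in total variation, of an array of independent variables in $\{0,1\}$ with means $1/p$.
\end{lem}

\begin{proof}
Regard the array as a random set $\mc{R}$ of pairs $(b,p)$. Define $\mc{R}'$ in the same way, but with the residues of $n$ modulo the primes $p$ replaced by independent uniform residues. For any set $\mc{S}$ of pairs, the Chinese remainder theorem and the inequality $w>H^2$ give
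$$
\mb{P}(\mc{S}\subseteq\mc{R})=\mb{P}(\mc{S}\subseteq\mc{R}')+O(x^{-1/2}),\qquad\mb{P}(\mc{S}\subseteq\mc{R}')\leq\prod_{(b,p)\in\mc{S}}\frac1p.
$$
By M\"obius inversion, any $[0,1]$-valued function of $\mc{R}$ can be written as $\phi(\mc{R})=\sum_{\mc{S}\subseteq\mc{R}}\phi_{\mc{S}}$ with $|\phi_{\mc{S}}|\leq2^{|\mc{S}|}$. For $K=H^3$ we have
$$
\Big|\phi(\mc{R})-\sum_{\mc{S}\subseteq\mc{R},\,|\mc{S}|<K}\phi_{\mc{S}}\Big|\leq3^K\binom{|\mc{R}|}K.
$$
Indeed, the left side vanishes if $|\mc{R}|<K$, and otherwise each $\mc{S}$ in the sum lies in some $K$-element subset of $\mc{R}$. The sum of $1/p$ over all pairs $(b,p)$ is at most $H^2\Lambda$. Taking expectations, we find that
$$
|\mb{E}\phi(\mc{R})-\mb{E}\phi(\mc{R}')|\ll\frac{(6H^2z)^K}{x^{1/2}}+\frac{(3H^2\Lambda)^K}{K!}\ll\frac1H.
$$
Finally, the parts of $\mc{R}'$ belonging to different primes are independent. The part belonging to $p$ is within $O(H^4/p^2)$ of $|\mc{H}|$ independent variables of mean $1/p$. These errors sum to $O(H^4/w)=O(1/H)$.
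\end{proof}

We use the fundamental lemma of the sieve \cite[Lemma 6.8 and Theorem 6.9]{FI} in the following form. Let $r\geq10$. Suppose that the density sifted out at $p$ is at most $r/p$ and vanishes for $p\leq p_0$. Suppose also that $p_0$ is so large in terms of $r$ that the $r$-dimensional sieve axiom holds with constant $2$. Then the primes up to $Z$ can be sifted using weights bounded by $1$ and of level $Z^{10r}$, with relative error at most $2^{10}e^{-r}<1/20$ in the upper and lower main terms.

\section{An Auxiliary Configuration and Proof of Proposition \ref{prop:config}}\label{sec:config}

\noindent\emph{Part 1: Choosing labels.}
Take a set $\mc{C}\subset\Gamma$ of $O_\e((\log r)^3)$ ``colours'' such that every $\zeta\in\Gamma$ with $\big|\log|\zeta|\big|\leq2(\log r)^3$ satisfies $\zeta\approx_\e\chi$ for some $\chi\in\mc{C}$. Choose labels $\chi_{e,j}\in\mc{C}$ independently and uniformly at random.

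Consider a colouring of some of the vertices in which at least half of the edges are fully coloured. Say that $e$ \emph{matches} if $v_j(e)$ has colour $\chi_{e,j}$ for every $j$. The probability that no edge matches is at most $\exp(-N^k/(2|\mc{C}|^k))$. There are at most $(|\mc{C}|+1)^{kN^{k-1}}$ such colourings, and $|\mc{C}|\ll(\log N)^3$. Hence, for large $N$, we can fix labels for which every such colouring has a matching edge.

Property (c) will follow, on colouring $v\in\mc{T}$ according to $\zeta_v/\Theta$, once we arrange that
\begin{equation}\label{eq:twist}
\kappa_{e,j}\approx_\e(\Theta\chi_{e,j})^{-1}\quad\text{for all }e\text{ and }j.
\end{equation}

\medskip
\noindent\emph{Part 2: The shifts and multipliers.}
Increase $p_0$ so that it is large in terms of $N$ and $\mbf{a}$. Let $n_0$ be as in the definition of admissibility. Let $W$ be a power of $\prod_{p\leq p_0}p$ in which each prime has a larger exponent than it has in any $n_0+a_j$. Fix an integer $R>2N\max|a_i-a_j|$. For a large integer $T\equiv1\pmod W$, put
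$$
q_e=T+W\sum_{i=1}^kR^ie_i,\qquad s_e=WT-W\sum_{i=1}^ka_iR^ie_i.
$$
The number
$$
b_{v_j(e)}:=a_jq_e+s_e=(a_j+W)T+W\sum_{i=1}^k(a_j-a_i)R^ie_i
$$
does not involve $e_j$, so it depends only on the vertex. All these integers are positive. By the choice of $R$, the $q_e$ are distinct, and so are the $b_v$ of a given type. Those of different types are distinct because $T$ is large. For every $M$,
\begin{equation}\label{eq:dilate}
M+b_{v_j(e)}=q_e\,(n_e(M)+a_j).
\end{equation}

In case (H), let $\mc{B}$ be the union of the sets in Lemma \ref{lem:ST}(b) for our $k$ forms, and put $t=k$. In case (D), let $\mc{B}=\emptyset$ and $C_1=20N^k$, choose a positive integer $C_2$ with $\mc{C}\subset[2^{-C_2},2^{C_2}]$, and put $t=2k(C_1+2C_2)$. We claim that there are arbitrarily large $T$ for which
\begin{itemize}
\item the $q_e$ are squarefree, pairwise coprime, and have no prime factor in $\mc{B}$;
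\item $\omega(q_e)\geq t$, and in case (D) also $\omega(q_e)\leq t+C_1$.
\end{itemize}

The differences $q_e-q_{e'}$ do not depend on $T$. For each prime $p>p_0$ dividing one of the non-zero differences, fix $T$ modulo $p$ so that $p\nmid\prod_eq_e$. This is possible as $p>N^k$, and it makes the $q_e$ pairwise coprime. For each $e$, select $t$ new primes $p\notin\mc{B}$, and fix $T$ modulo their squares so that $p\,\|\,q_e$.

In case (H), require further that $p\nmid\prod_eq_e$ for all remaining $p\leq p_1$, where $p_1$ is large. Within the resulting progression, the $T$ that violate the claim have upper relative density at most
$$
N^k\Big(\sum_{p>p_1,\,p\in\mc{B}}\frac1p+\sum_{p>p_1}\frac1{p^2}\Big)<1.
$$
In case (D), apply the fundamental lemma in dimension $N^k$. For large $Y$ it gives $\gg Y(\log Y)^{-N^k}$ values $T\leq Y$ in our progression for which no $q_e$ has a prime factor up to $Y^{1/C_1}$ other than those selected. For these $T$ we have $\omega(q_e)\leq t+C_1$, and for only $O(Y^{1-1/C_1})$ of them does some $q_e$ fail to be squarefree. This proves the claim, and we fix such a $T$.

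\medskip
\noindent\emph{Part 3: The residue class.}
Let $\mc{S}$ consist of the primes up to $p_0$, those dividing some $q_e$, and those dividing some $b_v-b_{v'}$ with $v\neq v'$. We choose $M_0>0$ by the Chinese remainder theorem, subject to three kinds of condition.

First, $M_0\equiv n_0\pmod W$. Then $M_0+b_v\equiv n_0+a_j\pmod W$ for $v$ of type $j$.

Secondly, let $p|q_e$. Then $p>p_0$, and $p$ determines $e$. We require $p|M_0+s_e$, and we are still free to place $n_e(M_0)$ in any class modulo any power of $p$. The $a_j$ are distinct modulo $p$ and $p>k$. We may therefore prescribe the exponents $\beta_{p,j}$ of $p$ in $n_e(M_0)+a_j$ arbitrarily, provided that at most one of $\beta_{p,1},\ldots,\beta_{p,k}$ is non-zero. We specify them below.

Thirdly, for the other $p\in\mc{S}$ we require $p\nmid\prod_v(M_0+b_v)$, as we may since $p>r$.

Let $c_v$ be the $\mc{S}$-part of $M_0+b_v$, and let $Q$ be a sufficiently high power of $\prod_{p\in\mc{S}}p$. The divisibility and coprimality statements in (a) then hold. Let $v$ have type $j$. The primes up to $p_0$ divide $c_v$ and $n_0+a_j$ to the same powers, and the other prime factors of $c_v$ lie outside $\mc{B}$. Hence $g_j(c_v)\neq0$. By \eqref{eq:dilate} and multiplicativity, (b) holds with
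$$
\kappa_{e,j}=\frac{g_j(c_{v_j(e)}/q_e)}{g_j(c_{v_j(e)})}=\prod_{p|q_e}\frac{g_j(p^{\beta_{p,j}})}{g_j(p^{\beta_{p,j}+1})}.
$$

In case (H) take $\Theta=1$. Assign a different prime factor $p$ of $q_e$ to each index $j$, leave this $\beta_{p,j}$ free, and set all other exponents to $0$. By Lemma \ref{lem:ST}(b), the numbers $\kappa_{e,j}$ then range independently over dense subsets of $\mb{R}$, so \eqref{eq:twist} can be satisfied.

In case (D) take $\Theta=2^{t-C_2}$. If all exponents are $0$, then $\kappa_{e,j}=2^{-\omega(q_e)}$. We can double one $\kappa_{e,j}$, leaving the others unchanged, by using up at most two prime factors of $q_e$. For $g=2^\omega$, an exponent $1$ replaces a factor $\frac12$ by $1$. For $g=d$, exponents $1$ and $2$ at two primes replace $\frac12\cdot\frac12$ by $\frac23\cdot\frac34$. To reach $(\Theta\chi_{e,j})^{-1}$ takes between $0$ and $C_1+2C_2$ doublings, and $q_e$ has enough prime factors to do this for all $j$. So \eqref{eq:twist} holds again.

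It remains to ensure that $g_j(c_v)\in m_0\Gamma$. This is already true with $m_0=1$ unless $g_j=d$. In that case put $m_0=2\prod_vd(c_v)$, and choose distinct primes $p_v\notin\mc{S}$. Alter $M_0$ within its class modulo $Q$ so that $p_v$ has exponent $m_0/d(c_v)-1$ in $M_0+b_v$. Then $p_v$ divides no other $M_0+b_{v'}$. After adding the $p_v$ to $\mc{S}$ and redefining $c_v$ and $Q$, we have $d(c_v)=m_0$ for every $v$, and the $\kappa_{e,j}$ are unchanged. \qed

\section{Sieve Estimates for the Vertices}\label{sec:sieve}

Fix $N$ large in terms of $k$, $\e$ and $C_0$, so that in particular $r\geq100$ and $(\log r)^3\geq C_0$. Fix $p_0$ large in terms of $r$, and then fix the data of Proposition \ref{prop:config}. None of these choices depends on $B$ or $x$. Let $y_j\in m_0\Gamma$ satisfy
\begin{equation}\label{eq:targets}
\log|y_j|=\alpha\Lambda+\sigma\xi_j\sqrt\Lambda+O(1),\qquad|\xi_j|\leq B\sqrt L.
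\end{equation}
Whenever a vertex $v$ and an index $j$ occur in the same formula, $j$ is the type of $v$. Put
$$
\delta_j=\Lambda^{-1/2}e^{-\xi_j^2/2},\qquad\delta_*=\prod_{v\in\mc{V}}\delta_j,\qquad J=1+\left\lceil\frac{r(1+B^2)L}{\log u}\right\rceil.
$$
Then $\delta_*\geq\Lambda^{-r(1+B^2)/2}$ and $J\ll\sqrt{L/\log L}$, so that
\begin{equation}\label{eq:J}
u^{1-J}\leq\delta_*/\Lambda,\qquad L^J\leq u^{O(1)}.
\end{equation}
The size of $\mc{L}$ is chosen so that both of these hold.

By Lemma \ref{lem:ST}(a), at least half of the primes in $(4u,8u]$ satisfy $|g_j(p)|\geq1/(2k)$ for all $j$. Sort these primes into $O(J^k)$ classes according to the signs and approximate sizes of the $g_j(p)$, and split the largest class into $N^k$ nearly equal parts. This yields disjoint sets $P_e$ $(e\in\mc{E})$ of primes in $(4u,8u]$, and numbers $\gamma_j$ with $1/(2k)\leq|\gamma_j|\leq2$, such that
\begin{equation}\label{eq:Pe}
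|P_e|\geq uL^{-O(1)},\qquad g_j(p)\approx_{\e/J}\gamma_j\quad(p\in P_e,\ 1\leq j\leq k).
\end{equation}
In case (D) no sorting is needed, and $\gamma_j=2$. Finally, define
$$
S_j(n)=\sum_{\substack{p|n,\ w<p\leq z\\|g_j(p)|\geq1/\Lambda}}h_j(p).
$$

\begin{prop}\label{prop:sieve}
At least $x\delta_*u^{-O(1)}$ integers $M\in(X,2X]$ with $M\equiv M_0\pmod Q$ have the following properties.
\begin{enumerate}[label=(\roman*)]
\item For all $e$ and $v$, the $P_e$-part of $M+b_v$ is a product of $J$ distinct primes if $v$ lies on $e$, and equals $1$ otherwise.
\item For all $v$ we have $\big|S_j(M+b_v)-\log|y_j|\big|\leq u^3$.
\item Put $\zeta_v=g_j(M+b_v)/y_j$. For at least half of the edges, every vertex $v$ of the edge satisfies $\zeta_v\in\Gamma$ and $\big|\log|\zeta_v/\Theta|\big|\leq2(\log r)^3$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\eta=r^{-3}$. We prescribe the prime factors of each $M+b_v$ up to $x^\eta$, and then show that the larger ones rarely contribute much.

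\medskip
\noindent\emph{Part 1: The small prime factors.}
Let $\mc{P}_j$ be the set of primes $e^u<p\leq x^{1/u}$ with $|g_j(p)|\geq1/\Lambda$. By Lemma \ref{lem:ST}(a), the primes $p\leq x$ with $|g_j(p)|<1/\Lambda$ have bounded sum of reciprocals. So Lemma \ref{lem:model} applies to $\mc{P}_j$, and $\prod_{p\in\mc{P}_j}(1-1/p)^{-1}\gg u^{-2}\log x$.

Let $\mc{A}$ be the set of tuples $\mbf{m}=(m_v)_{v\in\mc{V}}$ of pairwise coprime squarefree integers $m_v=m_v'm_v''$ such that:
\begin{enumerate}[label=(\arabic*)]
\item $m_v'$ consists of $J$ primes from $P_e$ for each edge $e$ through $v$;
\item $m_v''\leq x^\eta$ is a product of at most $\Lambda^2$ primes from $\mc{P}_j$, at most $u^2$ of which lie outside $(w,z]$;
\item $\big|h_j(c_vm_v)-\log|\Theta y_j|\big|\leq C_0$.
\end{enumerate}
Write $m=\prod_vm_v$. For $\mbf{m}\in\mc{A}$ we have $(m,Q)=1$, $m\leq x^{2r\eta}$ and
\begin{equation}\label{eq:recip}
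\sum_{p|m}\frac1p\ll\frac Ju+\Lambda^2e^{-u}=o(1).
\end{equation}

Split each $P_e$ into $k$ nearly equal parts, one for each vertex of $e$. Since $\binom nJ\geq(n/J)^J$, it follows from \eqref{eq:Pe} and \eqref{eq:J} that the sum of $\prod_v1/m_v'$ over pairwise coprime $(m_v')$ satisfying (1) is at least $L^{-O(J)}\geq u^{-O(1)}$.

Fix such a tuple $(m_v')$, and form the $m_v''$ independently by including each $p\in\mc{P}_j$ with probability $1/p$. As $h_j(c_vm_v')=O(J)$, Lemma \ref{lem:model}(b) shows that (3) holds for all $v$ with probability $\gg\delta_*$. The other conditions fail with much smaller probability:
\begin{itemize}
\item two of the $m_v''$ have a common factor with probability $O(e^{-u})$;
\item since $\mb{E}(m_v'')^{u/\log x}\ll1$, we have $m_v''>x^\eta$ with probability $O(e^{-\eta u})$;
\item by exponential moments and \eqref{eq:outside}, the two restrictions on the number of prime factors fail with probability at most $2^{-\Lambda^2}e^{O(\Lambda)}+2^{-u^2}e^{O(u\log u)}$.
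\end{itemize}
Thus $\mbf{m}\in\mc{A}$ with probability $\gg\delta_*$. A given value of $m_v''$ occurs with probability $\varphi(m_v'')^{-1}\prod_{p\in\mc{P}_j}(1-1/p)$. Using \eqref{eq:recip}, we conclude that
\begin{equation}\label{eq:mass}
\sum_{\mbf{m}\in\mc{A}}\frac1m\geq\delta_*(\log x)^ru^{-O(1)}.
\end{equation}

\medskip
\noindent\emph{Part 2: Sieving.}
For $\mbf{m}\in\mc{A}$, let $\mc{Z}(\mbf{m})$ be the set of $M\in(X,2X]$ with $M\equiv M_0\pmod Q$ such that, for every $v$,
$$
M+b_v=c_vm_v\ell_v,\qquad\text{where $\ell_v$ has no prime factor up to $x^\eta$}.
$$
These sets are disjoint, and we write $\mc{Z}$ for their union. Every $M\in\mc{Z}$ satisfies (i). It also satisfies (ii), because (2) and (3) give
$$
S_j(M+b_v)=h_j(m_v'')+O(u^2L)=\log|y_j|+O(u^2L).
$$
Put
$$
V=\prod_{p\leq x^\eta,\ p\nmid Q}\Big(1-\frac rp\Big),\qquad Z_{\mbf{m}}=\frac{XV}{Qm},\qquad Z=\sum_{\mbf{m}\in\mc{A}}Z_{\mbf{m}}.
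$$
By \eqref{eq:mass}, $Z\geq x\delta_*u^{-O(1)}$. In particular $x/\log x=o(Z)$.

The set $\mc{Z}(\mbf{m})$ arises from a progression of modulus $Qm$ by removing $r$ classes for each $p\leq x^\eta$ with $p\nmid Qm$, and one class for each $p|m$. We apply the fundamental lemma, whose remainder terms total $O(x^{11r\eta})$. In view of \eqref{eq:recip} we obtain
\begin{equation}\label{eq:FL}
|\mc{Z}(\mbf{m})|\geq\tfrac12Z_{\mbf{m}},\qquad|\{M\in\mc{Z}(\mbf{m}):p|\ell_v\}|\leq\frac{2Z_{\mbf{m}}}p\quad(x^\eta<p\leq x^{1/2}).
\end{equation}

\medskip
\noindent\emph{Part 3: The large prime factors.}
Call $v$ \emph{tame} for $M$ if $\ell_v$ is a product of at most $(\log r)^2$ distinct primes, each with $|g_j(p)|\geq1/r$. For such $v$ we have $|h_j(\ell_v)|\leq(\log r)^3$. Together with (3) and $g_j(c_v)\in m_0\Gamma$, this shows that $\zeta_v$ is as required in (iii). We claim that for each $v$,
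\begin{equation}\label{eq:tame}
|\{M\in\mc{Z}:\ v\text{ is not tame}\}|\ll Z/\log r
\end{equation}
for large $x$, with an \emph{absolute} implied constant.

There are $O(x^{1-\eta})$ values of $M$ for which $\ell_v$ is not squarefree. Next, $\ell_v$ has at most one prime factor above $x^{1/2}$, and $\sum_{x^\eta<p\leq x^{1/2}}1/p\ll\log r$. So by \eqref{eq:FL}, it has more than $(\log r)^2$ distinct prime factors for $O(Z/\log r)$ values of $M$. By \eqref{eq:FL} and Lemma \ref{lem:ST}(a), it has a prime factor $p\leq x^{1/2}$ with $|g_j(p)|<1/r$ for $O(Z(\log r)/r)$ values of $M$.

It remains to count, in case (H), those $M$ with $\ell_v=\ell p$, where $p>x^{1/2}$ and $|\lambda_j(p)|<1/r$. The polynomial $\Psi(t)=2(1-t^2/4)^{\lfloor r/2\rfloor}$ majorizes $1_{|t|<1/r}$ on $[-2,2]$, and $\int\Psi\,d\mu\ll r^{-1/2}$. Fix $\mbf{m}$ and $\ell$. Then $p\leq Y:=3X/(c_vm_v\ell)$, and we may assume that $Y\geq x^{1/2}$.

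The congruences for $M$ modulo $Q$ and modulo the $m_{v'}$ with $v'\neq v$ confine $p$ to one reduced class modulo $q_1=Qm/(c_vm_v)$. For each prime $\varpi\leq x^\eta$ not dividing $Qm$, the prime $p$ must avoid $r-1$ reduced classes modulo $\varpi$, and
$$
1-\frac{r-1}{\varpi-1}=\Big(1-\frac r\varpi\Big)\Big(1-\frac1\varpi\Big)^{-1}.
$$
We apply the upper bound sieve to the weights $\Psi(\lambda_j(p))$. By \eqref{eq:recip}, the main term is
$$
\ll\frac1{\sqrt r}\cdot\frac{YV}{q_1\log x}\prod_{\varpi\leq x^\eta}\Big(1-\frac1\varpi\Big)^{-1}\ll\frac\eta{\sqrt r}\cdot\frac{Z_{\mbf{m}}}\ell,
$$
with absolute constants. The sum of $1/\ell$ is at most $\prod_{x^\eta<\varpi\leq x}(1-1/\varpi)^{-1}\ll1/\eta$. So the main terms contribute $O(Z/\sqrt r)$ in all.

To bound the remainders, fix $m_v$ and $\ell$, which fixes $Y$, and sum over the other $m_{v'}$ and the sieve variable. Each modulus $q$ that arises is at most $Qx^{12r\eta}\leq Y^{1/r}$, and it occurs with total weight at most $(2r)^{\omega(q)}$. The Cauchy--Schwarz inequality, the trivial bound $E(Y;q)\ll Y/\varphi(q)$ and Lemma \ref{lem:ST}(c) give
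$$
\sum_{q\leq Y^{1/r}}(2r)^{\omega(q)}E(Y;q)\ll_{r,\lambda_j}\frac Y{(\log x)^3}.
$$
Summing over $m_v$ and $\ell$ gives $O_{r,\lambda_j}(x/\log x)=o(Z)$. This proves \eqref{eq:tame}.

As $N$ is large and $|\mc{Z}|\geq Z/2$, each vertex fails to be tame for a proportion at most $1/(4k)$ of $\mc{Z}$. On average over $M\in\mc{Z}$, at most a quarter of the edges therefore contain a vertex that is not tame. By Markov's inequality, (iii) holds for at least half of the $M\in\mc{Z}$.
\end{proof}

\section{Proof of Proposition \ref{prop:removal}}\label{sec:removal}

We may assume that $P$ is non-empty.

\medskip
\noindent\emph{Part 1: The dilations.}
Let $\mc{D}_m$ be the set of products of $m$ primes from $P$, with repetition allowed, and put $\Sigma_m=\sum_{D\in\mc{D}_m}1/D$. Write $\nu_p(D)$ for the exponent of $p$ in $D$. For $m\leq2u$ we have
$$
(m+1)\Sigma_{m+1}=\sum_{D\in\mc{D}_m}\frac1D\sum_{p\in P}\frac{\nu_p(D)+1}p\leq\frac{m+|P|}{4u}\,\Sigma_m\leq\Sigma_m,
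$$
since $|P|\leq2u$. Hence $\Sigma_{u+J}\leq u^{-J}\Sigma_u$.

The set $\mc{D}_u$ lies in $((4u)^u,(8u)^u]$, which is a union of $u$ dyadic intervals. Choose one of them, $(D_0,2D_0]$, that carries at least $\Sigma_u/u$ of the sum. Put $\mc{D}=\mc{D}_u\cap(D_0,2D_0]$ and $\Delta=|\mc{D}|/D_0$. Then
\begin{equation}\label{eq:Delta}
2D_0\leq H^{1/2},\qquad H^{-1/2}\leq\Delta\leq1,\qquad\Sigma_{u+J}\leq\Delta u^{1-J}.
\end{equation}

\medskip
\noindent\emph{Part 2: Short intervals.}
For an integer $0\leq t<4XD_0$, let
$$
\mc{W}(t)=\{(D,i):\ D\in\mc{D},\ 1\leq i\leq H,\ (t+i)/D\in\mc{M}\}.
$$
We have $|\mc{W}(t)|\leq2H$, and $\mc{W}(t)$ depends only on $t$ modulo
$$
q_0=Q\prod_{p\in P}p^{u+2}=x^{o(1)}.
$$
For $(D,i)\in\mc{W}(t)$ write $M=(t+i)/D$, so that
$$
D(M+b_v)=t+(i+Db_v).
$$
We call $i+Db_v$ the \emph{position} of $(D,i,v)$. It lies in $[1,2H]$. Since $F_v$ and $G_v$ are invariant under multiplication by $D$, their values at $M+b_v$ are their values at $t+i+Db_v$. We make two observations.

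First, \emph{the triples with $v\in\mc{I}$ occupy few positions}. For these triples, $D(M+b_v)$ is a multiple of an element of $\mc{D}_{u+J}$, and all such elements are at most $H$. Let $K$ be the number of distinct pairs $(v,i+Db_v)$ with $v\in\mc{I}$ and $(D,i)\in\mc{W}(t)$. By \eqref{eq:Delta},
\begin{equation}\label{eq:K}
K\leq|\mc{I}|\sum_{D'\in\mc{D}_{u+J}}\Big(\frac{2H}{D'}+1\Big)\leq3|\mc{I}|H\Delta u^{1-J}.
\end{equation}

Secondly, \emph{the triples with $v\notin\mc{I}$ have distinct positions}. Indeed, $D$ is the $P$-part of $D(M+b_v)$, so the position determines $D$ and $M+b_v$. The class of $M+b_v$ modulo $Q$ determines $v$, and then $M$ and $i$ are determined.

\medskip
\noindent\emph{Part 3: Sampling.}
Let $t$ be uniformly distributed among the integers in $[0,4XD_0)$ lying in a given class modulo $q_0$. Then $\mc{W}=\mc{W}(t)$, the positions and $K$ are all fixed. By the second observation and Lemma \ref{lem:indep}, the family $(G(M))_{(D,i)\in\mc{W}}$ is within $O(1/H)$, in total variation, of a family of independent variables $G'_{D,i}\in\{0,1\}$ of mean $\rho$.

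For each fixed $\mc{U}\subseteq\mc{W}$, we have $\mb{E}\exp(\sum_{\mc{U}}G'_{D,i})\leq\exp(2\rho|\mc{U}|)$, whence
$$
\mb{P}\Big(\sum_{(D,i)\in\mc{U}}G'_{D,i}>2\rho|\mc{U}|+K+\log H\Big)\leq\frac{e^{-K}}H.
$$
The set $\{(D,i)\in\mc{W}:F(M)=1\}$ varies with $t$, but it is determined by $K$ values of the functions $F_v$. It therefore belongs to a fixed list of at most $2^K$ subsets of $\mc{W}$. We take a union bound over this list for the variables $G'$, and only then pass from $G'$ to $G$. It follows that, outside an event of probability $O(1/H)$,
$$
\sum_{(D,i)\in\mc{W}}F(M)G(M)\leq2\rho\sum_{(D,i)\in\mc{W}}F(M)+K+\log H.
$$
On the exceptional event the left side is at most $2H$. Also, by \eqref{eq:Delta} and $J\leq u$,
$$
H\Delta u^{1-J}\geq8^u\geq\log H.
$$
Summing over all classes modulo $q_0$ and using \eqref{eq:K}, we obtain
$$
\sum_t\sum_{(D,i)\in\mc{W}(t)}F(M)G(M)\leq2\rho\sum_t\sum_{(D,i)\in\mc{W}(t)}F(M)+O\left(xH|\mc{D}|u^{1-J}\right).
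$$
A pair $(M,D)\in\mc{M}\times\mc{D}$ with $X<M\leq2X$ occurs here exactly $H$ times, namely with $t=DM-i$ for $1\leq i\leq H$. Every pair that occurs does so at most $H$ times, and has $M\leq4X+H\leq5X$. Dividing by $H|\mc{D}|$ completes the proof. \qed

\section{Proof of Theorems \ref{thm:cusp} and \ref{thm:div}}\label{sec:deduc}

\begin{proof}[Proof of the lower bounds]
We keep the notation of Section \ref{sec:sieve}. For each $M$ supplied by Proposition \ref{prop:sieve}, Proposition \ref{prop:config}(c) gives an edge $e$ with
\begin{equation}\label{eq:hit}
\kappa_{e,j}\,g_j(M+b_{v_j(e)})\approx_{2\e}y_j\qquad(1\leq j\leq k).
\end{equation}
Fix an edge $e$ that serves for at least $x\delta_*u^{-O(1)}$ of these $M$.

We apply Proposition \ref{prop:removal} with $P=P_e$ and with $\mc{I}$ the set of vertices of $e$. Let $n^\flat$ denote $n$ divided by its $P$-part, and define
\begin{align*}
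F_v(n)=1&\iff\kappa_{e,j}\gamma_j^Jg_j(n^\flat)\approx_{3\e}y_j&&(v\in\mc{I}),\\
G_v(n)=1&\iff\big|S_j(n)-\log|y_j|\big|\leq u^3&&(v\notin\mc{I}).
\end{align*}
By \eqref{eq:outside} and Lemma \ref{lem:model}(b), $\rho_v\ll u^3\delta_j$.

For $M\in\mc{M}$ and $v\in\mc{I}$, it follows from \eqref{eq:Pe} that $g_j(M+b_v)$ differs from $\gamma_j^Jg_j((M+b_v)^\flat)$ by a factor in $[e^{-\e},e^\e]$. Hence, by (i), (ii) and \eqref{eq:hit}, each of our integers $M$ lies in $\mc{M}$ and has $F(M)=G(M)=1$. Proposition \ref{prop:removal} and \eqref{eq:J} now give
$$
x\delta_*u^{-O(1)}\ll\frac{u^{3r}\delta_*}{\delta_1\cdots\delta_k}\sum_{\substack{M\leq5X\\M\in\mc{M}}}F(M)+\frac{x\delta_*}\Lambda.
$$
The last term is negligible because $u=\Lambda^{o(1)}$. So at least $x\delta_1\cdots\delta_ku^{-O(1)}$ integers $M\in\mc{M}$ with $M\leq x/2$ have $F(M)=1$. For each of them, Proposition \ref{prop:config}(b) shows that $n=n_e(M)$ satisfies
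$$
g_j(n+a_j)\approx_{4\e}y_j\qquad(1\leq j\leq k).
$$
These integers $n$ are distinct and lie in $[1,x]$.

In case (H), replacing $\e$ by $\e/8$ gives the lower bound of Theorem \ref{thm:cusp}. In case (D) we take $y_j=m_02^{t_j}$, which satisfies \eqref{eq:targets}. Since $\e=0$, this gives the lower bounds of Theorem \ref{thm:div}.
\end{proof}

\begin{proof}[Proof of the upper bounds]
Write $n+a_j=n_j'n_j''n_j'''$, where the three factors are composed of primes in $[2,w]$, $(w,z]$ and $(z,\infty)$ respectively. For $p\leq w$, let $p^{\nu(p)}$ be the least power of $p$ exceeding $w^2$. Discard those $n\leq x$ for which, for some $j$,
\begin{itemize}
\item $p^{\nu(p)}|n+a_j$ for some $p\leq w$, or $p^2|n+a_j$ for some $p>w$;
\item $d(n_j')>e^u$ or $\omega(n_j''')>u^2$; or
\item $n_j'''$ has a prime factor with $|g_j(p)|<e^{-u}$.
\end{itemize}
The first condition removes $O(x/w)$ integers. The mean values of $d(n_j')$ and $2^{\omega(n_j''')}$ are $O(\log w)$ and $O(H^4)$, so the second removes $O(xe^{-u/2})$. The third removes $O(xe^{-u/2})$ by Lemma \ref{lem:ST}(a). These amounts are negligible. For the remaining $n$, if $g_j(n+a_j)\neq0$ then
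\begin{equation}\label{eq:split}
h_j(n+a_j)=h_j(n_j')+\sum_{p|n+a_j,\ w<p\leq z}h_j(p)+O(u^3).
\end{equation}

Fix the class of $n$ modulo $\prod_{p\leq w}p^{\nu(p)}=x^{o(1)}$. Unless the whole class was discarded, this fixes every $n_j'$. By Lemma \ref{lem:indep} we may treat the events $p|n+a_j$ in \eqref{eq:split} as independent, at a cost of $O(1/H)$ in probability. Condition on those events for which $|g_j(p)|<1/\Lambda$. By Lemma \ref{lem:model}(a), each of the $k$ independent sums then lies in any given interval of length $O(u^3)$ with probability $O(u^3\Lambda^{-1/2})$. This proves the upper bound of Theorem \ref{thm:cusp}.

In case (D) no conditioning is needed, and $0\leq h_j(n_j')\leq u$. So Lemma \ref{lem:model}(b) bounds the $j$th probability by $O(u^3\delta_j)$. This proves the upper bounds of Theorem \ref{thm:div}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:tau} and \ref{cor:runs}]
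In the argument just given, condition also on the sum with $j=1$. We find that there are $O(x(u^3\Lambda^{-1/2})^{k-1})$ integers $n\leq x$ for which the $g_j(n+a_j)$ are non-zero and $h_j(n+a_j)=h_1(n+a_1)+O(1)$ for all $j$. Since $\tau(n)=\lambda(n)n^{11/2}$ for the primitive form of weight $12$ and level $1$, this gives the upper bounds in both corollaries.

The lower bound in Corollary \ref{cor:runs} follows on summing Theorem \ref{thm:div} over $t_1=\cdots=t_k=t$ with $|t-\Lambda|\leq\sqrt\Lambda$.

In Corollary \ref{cor:tau}, the tuple $\mbf{a}$ is admissible with $n_0=0$. Let $\mc{J}$ be the set of integers $t$ with $|t+\Lambda/2|\leq\sqrt\Lambda$. Put $\vartheta_1=1$, and let $\vartheta_j$ be the midpoint of $I_j$ for $j\geq2$. Apply Theorem \ref{thm:cusp} with a small $\e$ and $y_j=\vartheta_je^t$, for each $t\in\mc{J}$. The sets counted are disjoint, and all their sufficiently large elements have the required ratios, since $(n+a_j)/(n+a_1)\to1$. This proves the first assertion. For the second, take $y_j=\pm e^{t_j}$ with the prescribed signs, and sum over the $\gg\Lambda^{k/2}$ tuples $t_1<\cdots<t_k$ in $\mc{J}$. Taking all signs positive gives Conjecture \ref{conj:KM}.
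\end{proof}

\end{document}
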